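\documentclass[11pt,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\F{\mathbb F}
\def\Z{\mathbb Z}
\def\E{\mathsf E}
\def\T{\mathsf T}
\def\H{\mathbf H}
\def\I{\mathbf I}
\def\Ex{\mathbb E}
\def\P{\mathcal P}
\def\G{\Gamma}
\def\le{\leqslant}
\def\ge{\geqslant}

\title{Optimal energy inequalities for small multiplicative subgroups in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\G$ be a multiplicative subgroup of order $N$ in a finite field of characteristic $2$. For all $k\ge2$ and $\epsilon>0$ we prove that its additive energies satisfy
$$\T_k(\G)\ll N^{k+\epsilon},\qquad\mbox{in particular}\qquad \E(\G)\ll N^{2+\epsilon},$$
provided that no subfield of size at most $N^{C(k,\epsilon)}$ contains more than $N^{1/2}$ elements of $\G$. Both the exponent $k$ and the threshold $N^{1/2}$ are best possible.

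This establishes the energy form of the weak Erd\H os--Szemer\'edi conjecture for subgroups in characteristic $2$. The main step is a sharp bound on the concentration of $\G$ in cosets of an additive subspace, and it holds in every fixed characteristic.
\end{abstract}

\section{Introduction and results}

Let $F$ be a finite field of characteristic $p$. For $A\subseteq F$ write
$$\T_k(A):=|\{(a_1,\ldots,a_k,a_1',\ldots,a_k')\in A^{2k}:\ a_1+\cdots+a_k=a_1'+\cdots+a_k'\}|,$$
and let $\E(A):=\T_2(A)$ be the additive energy. The trivial solutions give $\T_k(A)\ge|A|^k$.

The sum--product conjecture of Erd\H os and Szemer\'edi \cite{ES} is now known to fail over the reals and over function fields \cite{BSSZ}. Its endpoint case, the {\em weak} conjecture, says that very few products force almost the largest possible number of sums. In positive characteristic subfields have to be excluded, and a natural formulation in terms of energy is the following.

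\begin{conjecture}[Few products, small energy]\label{conj}
For every $\epsilon>0$ there is $\delta>0$ with the following property. Suppose that $|AA|\le|A|^{1+\delta}$, and that $|A\cap xH|\le|A|^{1/2}$ for all $x\in F$ and all subfields $H$ with $|H|\le|A|^{1/\delta}$. Then $\E(A)\ll_\epsilon|A|^{2+\epsilon}$.
\end{conjecture}

The analogue over $\mathbb C$ is a theorem of Mudgal \cite{Mud}, which rests on the work of Gowers, Green, Manners and Tao \cite{GGMT} and on the subspace theorem. The latter has no counterpart over finite fields. Rudnev, Shakan and Shkredov \cite{RSS} broke the threshold $3/2$ for the difference set of a set with few products. They asked for a corresponding statement about energy, and also for estimates whose range of validity depends on $|F|$ rather than on $p$.

The model case is a multiplicative subgroup $\G$, whose order we always denote by $N$. In $\F_p$, Heath-Brown and Konyagin \cite{HBK} proved $\E(\G)\ll N^{5/2}$ for $N<p^{2/3}$, and Murphy, Rudnev, Shkredov and Shteinikov \cite{MRSS} lowered the exponent to $49/20+o(1)$ for $N\le p^{1/2}$. The Szemer\'edi--Trotter theorem has recently been extended to positive characteristic by Lewko \cite{Lew} and by Miao and Xie \cite{MX}, but it says nothing when $p$ is fixed and the sets grow. For fixed $p$, the published energy bounds known to us save only a small power over $N^3$, see \cite{BC,Moh}. Cochrane, Cochrane and Spencer \cite{CCS} have shown that $|\G+\G|\gg N^{3/2}$ if $\G$ generates $F$ and $N<|F|^{2/3}$. They also point out that this does not come from an energy bound, since subfields can make the energy large.

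We determine the correct exponent in characteristic $2$. The influence of subfields is measured by
$$h_C(\G):=\max_{|H|\le N^C}|\G\cap H|=\max_{m\le C\log_pN}\gcd(N,p^m-1),$$
where $H$ runs over the subfields of $F$, and an empty maximum is $1$. Convolution is additive, and norms are taken with respect to counting measure. The constants in $\ll,\gg$ may depend on $p,k,\epsilon$.

\begin{theorem}[Energy]\label{t:en}
Let $p=2$. For all $k\ge1$ and $\epsilon>0$ there is $C$ such that for every subgroup $\G\le F^*$ and every function $f:F\to\mathbb C$ supported on at most $N^k$ points,
\begin{equation}\label{e:main}
\|1_\G*f\|_2^2\le CN^{\epsilon}\max\big(N,\,h_C(\G)^2\big)\,\|f\|_2^2 .
\end{equation}
\end{theorem}

Both terms in the maximum are necessary. The ratio $\|1_\G*f\|_2^2/\|f\|_2^2$ equals $N$ for a point mass, and is at least $|\G\cap H|^2$ for $f=1_H$.

\begin{corollary}[Many sums]\label{c:main}
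Let $p=2$. For all $k\ge2$ and $\epsilon>0$ there is $C$ such that if $h_C(\G)\le N^{1/2}$, then
$$\T_k(\G)\ll N^{k+\epsilon},\qquad |\G+B|\gg N^{1-\epsilon}|B|,\qquad |\G\cap(\G+x)|\ll N^{1/2+\epsilon}$$
for all $B\subseteq F$ with $|B|\le N^k$ and all $x\ne0$. The hypothesis holds if $F=\F_{2^n}$ with $n$ prime and $N<|F|^{1/C}$. It also holds for all but $X^{1/2+o(1)}$ of the odd orders $N\le X$.
\end{corollary}

The threshold $N^{1/2}$ cannot be raised. Indeed, $\T_k(\G)\ge|\G\cap H|^{2k}/|H|$ by the Cauchy--Schwarz inequality. So if $|H|\le N^{K}$ and $|\G\cap H|\ge N^{1/2+c}$, then $\T_k(\G)\ge N^{k+2ck-K}$, which contradicts the first conclusion for large $k$.

For an $\F_p$-subspace $W\subseteq F$ put
$$\P(W):=\{(a,a')\in\G\times\G:\ a-a'\in W\}.$$
Theorem \ref{t:en} is deduced from the next statement, in which $p$ is arbitrary.

\begin{theorem}[Subspaces]\label{t:sub}
For every prime $p$ and all $K,\epsilon>0$ there is $C$ such that for every subgroup $\G\le F^*$ and every subspace $W$ with $|W|\le N^K$,
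$$|\P(W)|\le CN^\epsilon\max\big(N,\,h_C(\G)^2\big).$$
\end{theorem}

We do not settle Conjecture \ref{conj} in general. The proof uses the invariance of $\G$ under all powers of the Frobenius map, so it covers neither arbitrary sets with few products nor prime fields. The restriction to $p=2$ in Theorem \ref{t:en} enters only through Theorem \ref{t:cz} below. Our constants come from a compactness argument and are not explicit.

No incidence bounds are used. An entropy argument turns excess energy into a deficit for sums of {\em independent} variables, and a theorem of Cohen and Zakharov \cite{CZ} turns this into a subspace $W$ with $\P(W)$ large. For a nearly extremal $W$, the subspaces $W/a$ and their Frobenius conjugates are forced to overlap. The overlaps have small products and essentially lie in one Frobenius-invariant subspace, which produces a subfield.

Several of the devices are borrowed. Conditionally independent copies are used as in the entropic Balog--Szemer\'edi--Gowers theorem, see \cite{GGMT}. Extracting an invariant object from a submodular function is the idea behind Hamidoune's atoms \cite{Ham}; compare \cite{KP} for almost invariant subspaces. The description of Frobenius-invariant subspaces by roots of unity is standard in the theory of cyclic codes.

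\section{Preliminaries}

Logarithms and entropies are to base $p$, and $\ell:=\log N$. Subspaces and dimensions are over $\F_p$ unless stated otherwise. We write $\H$ for Shannon entropy, $\I$ for mutual information, and $\sigma(x):=x^p$. For subspaces $X,Y\subseteq F$, the {\em span} of the products $xy$ is denoted by $X\cdot Y$, and $X^{(j)}:=X\cdots X$ with $j$ factors.

Besides the Pl\"unnecke--Ruzsa inequalities and Ruzsa's covering lemma \cite{TV}, we need three results from the literature. All vector spaces in them are finite.

\begin{theorem}[\cite{GGMT,GGMT2}]\label{t:pfr}
There is $C_1=C_1(p)\ge1$ such that every nonempty subset $A$ of an $\F_p$-space with $|A+A|\le K|A|$ is covered by at most $(2K)^{C_1}$ cosets of a subspace of size at most $|A|$.
\end{theorem}

The second is the case of two identically distributed variables in the entropic theorem of Cohen and Zakharov \cite{CZ}. See Park \cite{Park} for this form and for the optimal order of the constant.

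\begin{theorem}\label{t:cz}
For every $\epsilon>0$ there is $C$ with the following property. If $X,X'$ are independent copies of a random variable in an $\F_2$-space, then there is a subspace $W$ with $\dim W\le C\,\H(X)$ and
$$\H(X\bmod W)\le\H(X+X')-\H(X)+\epsilon\H(X).$$
\end{theorem}

The third compares the slice rank and the analytic rank of a trilinear form \cite{AKZ,CM}. A proof valid over all finite fields is in \cite{Lam}.

\begin{theorem}\label{t:rank}
There is an absolute constant $C_0\ge1$ with the following property. Let $B:Y\times V\to M$ be a bilinear map of $\F_p$-spaces, vanishing on a proportion at least $p^{-r}$ of the pairs $(y,v)$. Then there are subspaces $Y'\subseteq Y$, $V'\subseteq V$ of codimension at most $C_0(r+1)$ such that $B(Y',V')$ spans a space of dimension at most $C_0(r+1)$.
\end{theorem}

A real function $\Phi$ of subspaces is {\em submodular} if $\Phi(X+X')+\Phi(X\cap X')\le\Phi(X)+\Phi(X')$. For fixed $Y$, the functions $\pm\dim X$, $\dim(X\cdot Y)$ and $-\dim(X\cap Y)$ are submodular.

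\begin{lemma}\label{l:min}
Let $\Phi$ be submodular on the subspaces of a $\sigma$-invariant subspace of $F$, and let $\Phi(\sigma X)=\Phi(X)$ for all $X$. Then $\Phi$ has a $\sigma$-invariant minimiser.
\end{lemma}
\begin{proof}
By submodularity the intersection of two minimisers is a minimiser. So there is a unique smallest one, and $\sigma$ preserves it.
\end{proof}

The next lemma is Lecouvey's linear version \cite{Lec} of Pl\"unnecke's inequality. We include the short proof, which follows Petridis \cite{Pet}.

\begin{lemma}\label{l:pl}
If $V\ne0$ and $\dim(V\cdot B)\le K\dim V$, then $\dim B^{(j)}\le K^j\dim V$ for all $j\ge1$.
\end{lemma}
\begin{proof}
Choose $0\ne V'\subseteq V$ minimising $K_0:=\dim(V'\cdot B)/\dim V'$. It suffices to show that $\dim(V'\cd B\cdot Y)\le K_0\dim(V'\cdot Y)$ for all subspaces $Y$. We use induction on $\dim Y$. Write $Y=Y'\oplus\F_py$ and $V''=\{v\in V':vy\in V'\cdot Y'\}$. Since $(V''\cdot B)y\subseteq V'\cdot B\cdot Y'$,
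\begin{align*}
\dim(V'\cdot B\cdot Y)&\le\dim(V'\cdot B\cdot Y')+\dim(V'\cdot B)-\dim(V''\cdot B)\\
&\le K_0\big(\dim(V'\cdot Y')+\dim V'-\dim V''\big)=K_0\dim(V'\cdot Y).\qedhere
\end{align*}
\end{proof}

\section{Proof of Theorem \ref{t:en}}

In this section we assume Theorem \ref{t:sub}, whose proof is independent and is given in the next one. The following lemma uses only the additive structure.

\begin{lemma}\label{l:ind}
Let $|A|=N\ge2$ and $0<\eta<1$. Let $f\ge0$ be a nonzero function supported on at most $N^k$ points, with $\|1_A*f\|_2^2=N^\theta\|f\|_2^2$. Then there are a power of two $m\le m_0(k,\eta)$ and independent identically distributed variables $a_1,\ldots,a_m\in A$ such that
\begin{equation}\label{e:ind}
2\H(a_1)-\frac1m\H(a_1+\cdots+a_m)\ge(\theta-\eta)\ell .
\end{equation}
\end{lemma}
\begin{proof}
Put $g=1_A*f$, and let the pair $(X_0,a)$ have law $f(x)1_A(a)g(x+a)/\|g\|_2^2$. Then $\H(X_0)\le k\ell$ and
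$$\H(X_0,a)=\log\|g\|_2^2-\Ex\log f(X_0)-\Ex\log g(X_0+a).$$
Gibbs' inequality gives $\H(X_0)\le\log\|f\|_2^2-2\Ex\log f(X_0)$, and similarly for $X_0+a$ and $g$. Hence
$$\H(a\mid X_0)+\H(a\mid X_0+a)=2\H(X_0,a)-\H(X_0)-\H(X_0+a)\ge\theta\ell .$$

Given the pair $(X_j,a)$, let $a'$ be a copy of $a$ which is conditionally independent of it given $X_j$, and put $X_{j+1}=X_j+a'$. Thus $\H(X_j)\le(k+j)\ell$. Write
$$s_j=\H(a\mid X_j),\qquad t_j=\H(a\mid X_j+a),\qquad\delta_j=\I(a;X_j\mid X_j+a').$$
Since $\H(a\mid X_j,a')=s_j$, we have $s_{j+1}=s_j+\delta_j$. Given $X_j+a$, the variables $a$ and $X_j$ determine each other. Using this and the symmetry between $a$ and $a'$, we get
$$t_{j+1}\ge\H(a\mid X_j+a,\,a')=t_j-\I(X_j;a'\mid X_j+a)=t_j-\delta_j .$$
So $s_j+t_j\ge\theta\ell$ for every $j$, while $\sum_j\delta_j\le\ell$. As the harmonic series diverges, some $j\le j_0(k,\eta)$ satisfies $\delta_j\le\eta^2\ell/(8(k+j))$. Fix it, put $X=X_j$, and let $m$ be the power of two with $2(k+j)/\eta\le m<4(k+j)/\eta$.

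Let $a_1,\ldots,a_m$ be conditionally independent copies of $a$ given $X$. Let $S$ be their sum, and let $\hat a_i$ be the tuple with $a_i$ omitted. Then
$$\I(a_i;\hat a_i\mid X+a_i)=\H(\hat a_i\mid X+a_i)-\H(\hat a_i\mid X,a_i)\le(m-1)(s_{j+1}-s_j)\le m\delta_j .$$
By the chain rule,
$$\H(a_1,\ldots,a_m\mid X+S)\ge\sum_i\H(a_i\mid X+a_i,\,\hat a_i)\ge m(t_j-m\delta_j).$$
Further conditioning on $X$ costs at most $\H(X)$, and $\H(a_1,\ldots,a_m\mid X,S)=ms_j-\H(S\mid X)$. Therefore
$$2s_j-\frac1m\H(S\mid X)\ge s_j+t_j-m\delta_j-\frac{\H(X)}m\ge(\theta-\eta)\ell .$$
Conditioning on a suitable value of $X$ gives \eqref{e:ind}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:en}]
We may assume that $N\ge2$ and that $f\ge0$ is nonzero. Apply Lemma \ref{l:ind} with $A=\G$, and write $m=2^J$. Let $S_j=a_1+\cdots+a_{2^j}$ and $u_j(W)=\H(S_j\bmod W)$. We look for a subspace $W$ with
\begin{equation}\label{e:free}
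u_{j+1}(W)\ge2u_j(W)-\eta\ell\qquad(0\le j<J).
\end{equation}
Start with $W=0$. If \eqref{e:free} fails for some $j$, apply Theorem \ref{t:cz} to $S_j\bmod W$ with parameter $\eta/(2m)$. This enlarges $W$ by $O_{k,\eta}(\ell)$ dimensions and lowers $u_j$ by at least $\eta\ell/2$. None of the $u_i$ increases, and initially $\sum_{i<J}u_i\le m\ell$. So the process stops after at most $2m/\eta$ steps, with $\dim W=O_{k,\eta}(\ell)$.

Iterating \eqref{e:free} gives $u_0(W)\le\H(S_J)/m+\eta\ell$. Two copies of $a_1$, conditionally independent given $a_1\bmod W$, form a pair in $\P(W)$. Hence, by \eqref{e:ind},
$$\log|\P(W)|\ge2\H(a_1)-u_0(W)\ge(\theta-2\eta)\ell .$$
Now take $\eta=\min(\epsilon,1)/4$ and apply Theorem \ref{t:sub} with $\epsilon/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
Use \eqref{e:main} with $\epsilon/k$. Taking for $f$ the $j$-fold convolution of $1_\G$ gives $\T_{j+1}(\G)\ll N^{1+\epsilon/k}\T_j(\G)$ for $j<k$, and $\T_1(\G)=N$. Taking $f=1_B$ and using the Cauchy--Schwarz inequality gives the bound on $|\G+B|$. The quantity $|\G\cap(\G+x)|$ is constant on cosets of $\G$, so $N|\G\cap(\G+x)|^2\le\E(\G)$.

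The claim about prime $n$ is clear. If $N\le X$ violates the hypothesis, then $N=N'N''$, where $N'<X^{1/2}$ and $N''$ divides $2^m-1$ for some $m\le C\log X$. By the divisor bound there are $X^{o(1)}$ choices for $N''$.
\end{proof}

\section{Proof of Theorem \ref{t:sub}}

Suppose that the theorem fails for some $p,K,\epsilon$. Then for every integer $i\ge1$ there are a field $F_i$, a subgroup $\G_i$ of order $N_i$ and a subspace $W_i$ of size at most $N_i^K$, such that
\begin{equation}\label{e:fail}
|\P(W_i)|>iN_i^\epsilon\max\big(N_i,\,h_i(\G_i)^2\big).
\end{equation}
In particular $N_i\to\infty$. Fix a non-principal ultrafilter on the indices. From now on all elements, sets and subspaces are sequences indexed by $i$, and we suppress the index. Limits are taken along the ultrafilter, assertions are made for a set of indices belonging to it, and constants do not depend on $i$. Let $n=\dim F$ and
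$$d(S):=\lim\frac{\log|S|}{\ell}.$$
A subspace $V$ is {\em bounded} if $d(V)<\infty$, and {\em positive} if $d(V)>0$. If some limit is finite, or positive, for every sequence of parameters, then it is so uniformly in the parameters: choose the worst parameter for each $i$.

Let $\rho\le2$ be the supremum of $d(\P(W))$ over all bounded subspaces $W$. By \eqref{e:fail},
\begin{equation}\label{e:rho}
\rho\ge\epsilon+\max\big(1,\,2d(\G\cap H)\big)\quad\mbox{for every bounded subfield }H.
\end{equation}
We will construct a subfield violating this, after five lemmas.

\medskip
Write $X\sim Y$ if $X,Y$ are positive and $X\cdot Y$ is bounded. Lemma \ref{l:pl}, applied with $B=X+Y$, shows that $V\sim X$ and $V\sim Y$ imply $X\sim Y$. Call $X$ {\em ring-like} if $X\sim X$. Thus $X\sim Y$ forces both subspaces to be ring-like, and $\sim$ is an equivalence relation on ring-like subspaces. A class is preserved under passing to a positive subspace, and under taking the sum of a constant number of nonzero dilates. If $X$ is ring-like, then every $X^{(j)}$ is bounded, again by Lemma \ref{l:pl}. Since $\sigma X\subseteq X^{(p)}$, it follows that $\sigma X\sim X$.

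\begin{lemma}\label{l:free}
Let $Y,V$ be positive and bounded, and suppose that no subspaces $Y'\subseteq Y$, $V'\subseteq V$ satisfy $Y'\sim V'$. Let $y_1,y_2,\ldots$ be independent and uniform in $Y$. Then for every constant $r$,
$$\lim\ell^{-1}\Ex\dim(y_1V+\cdots+y_rV)=r\,d(V).$$
\end{lemma}
\begin{proof}
Let $\Delta_r$ be the increment of the left-hand side from $r-1$ to $r$. These increments do not increase, and $\Delta_1=d(V)$. Suppose that their limit $\Delta$ is less than $d(V)$. Take a small $\delta>0$, and $r$ with $\Delta_{r+1}\le\Delta+\delta$. Put
$$T=y_1V+\cdots+y_rV,\qquad K(y)=\{v\in V:\ yv\in T\}.$$

Let $y,y'$ be two further independent uniform elements of $Y$. The expected dimension of $K(y)$ is $(d(V)-\Delta_{r+1}+o(1))\ell$. The kernel of the map
$$V\oplus V\to F/T,\qquad(v,v')\mapsto yv+y'v',$$
contains $K(y)\oplus K(y')$, with expected codimension $(\Delta_{r+1}-\Delta_{r+2}+o(1))\ell$. It also contains the diagonal copy of $K(y+y')$. So multiplication by $y$, as a map $K(y+y')\to F/T$, has expected rank at most $(\delta+o(1))\ell$.

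The elements $y$ and $y+y'$ are independent. By averaging we can therefore fix $T$ and $V_0=K(y+y')$ so that the mean rank $R$ of $y:V_0\to F/T$, over $y\in Y$, satisfies
$$\dim V_0-\delta^{-1/2}R\ge\big(d(V)-\Delta-\delta-\delta^{1/2}-o(1)\big)\ell .$$
For small $\delta$ this gives $d(V_0)\ge(d(V)-\Delta)/2$ and $R\le\delta^{1/2}\dim V$. By Jensen's inequality, $yv\in T$ for a proportion at least $p^{-R}$ of the pairs in $Y\times V_0$. If $\delta$ is small enough, Theorem \ref{t:rank} yields positive $Y'\subseteq Y$ and $V'\subseteq V_0$ with $Y'\cdot V'$ bounded. This is a contradiction.
\end{proof}

\begin{lemma}\label{l:class}
If $Y_1,\ldots,Y_m$ are ring-like and pairwise inequivalent, then $d(Y_1+\cdots+Y_m)=d(Y_1)+\cdots+d(Y_m)$.
\end{lemma}
\begin{proof}
We use induction on $m$. Put $V=Y_1+\cdots+Y_{m-1}$ and $X=V\cap Y_m$. We must show that $d(X)=0$.

Fix $r$. By Lemma \ref{l:free} there are $y_1,\ldots,y_r\in Y_m$ such that $Y_j':=y_1Y_j+\cdots+y_rY_j$ has $d(Y_j')=r\,d(Y_j)$ for every $j<m$. As $Y_j'\sim Y_j$, the induction hypothesis gives $d(Y_1'+\cdots+Y_{m-1}')=r\,d(V)$. So the map $(v_1,\ldots,v_r)\mapsto\sum y_tv_t$ on $V^{\oplus r}$ has a kernel of dimension $o(\ell)$. It sends $X^{\oplus r}$ into $Y_m^{(2)}$, whence $r\,d(X)\le d(Y_m^{(2)})$. Let $r\to\infty$.
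\end{proof}

\begin{lemma}\label{l:frob}
Let $T$ be a bounded $\sigma$-invariant subspace, and let $Y\subseteq T$ be ring-like. Then there is a bounded subfield $H$ such that $H\cap Y$ is positive.
\end{lemma}
\begin{proof}
The sequences of integers $b$ with $\sigma^bY\sim Y$ form a group, which contains the constant sequences. All the $\sigma^bY$ lie in $T$, so by Lemma \ref{l:class} this group has some finite index $m$. Every sequence differs from a multiple of $m$ by a constant, on a set in the ultrafilter. So the group contains every sequence. Consequently there is a constant $K_1$ with $\dim(Y\cdot\sigma^bY)\le K_1\ell$ for all $b\in\Z/n\Z$.

Put $\lambda=2K_1/d(Y)$. By Lemma \ref{l:min}, the function
$$\Phi(X)=\Ex_{b\in\Z/n\Z}\dim(X\cdot\sigma^bY)-\lambda\dim X\qquad(X\subseteq T)$$
has a $\sigma$-invariant minimiser $X$. From $\Phi(X)\le\Phi(X+Y)$ we get $\lambda\dim\big(Y/(X\cap Y)\big)\le K_1\ell$, so $X\cap Y$ is positive. From $\Phi(X)\le\Phi(0)=0$ we get $X\sim\sigma^bY$ for some $b$. Hence $X^{(3)}$ is bounded. It remains to place $X$ in a bounded subfield.

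By the normal basis theorem, $X=\ker\phi(\sigma)$ for a divisor $\phi\in\F_p[t]$ of $t^n-1$. Let $n'$ be the largest divisor of $n$ prime to $p$, and $\zeta\in\overline{\F}_p$ a primitive $n'$-th root of unity. Let $D_s$ be the multiplicity of $\zeta^s$ as a root of $\phi$, and put
$$S=\{s\in\Z/n'\Z:\ D_s>0\},\qquad D=\max_sD_s .$$
The set $S$ is invariant under multiplication by $p$.

The map $x\mapsto(\sigma^jx)_j$ identifies $F\otimes\overline{\F}_p$ with the algebra of functions on $\Z/n\Z$, and $\sigma$ with the shift. Let $\chi_s(j)=\zeta^{sj}$, and let $\Pi_r$ be the kernel of $(\sigma-1)^r$. Then
$$X\otimes\overline{\F}_p=\bigoplus_{s\in S}\chi_s\Pi_{D_s},\qquad\dim\Pi_{D_s}=D_s,\qquad1\in\Pi_{D_s}.$$
If $D_{s_0}=D$, then $X^{(3)}\otimes\overline{\F}_p$ contains the independent subspaces $\chi_{s_0+s}\Pi_D$, $s\in S+S$. Hence
\begin{equation}\label{e:S}
\dim X\le D|S|\le D|S+S|\le\dim X^{(3)} .
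\end{equation}
In particular $|S+S|\le K_2|S|$ for a constant $K_2$.

Let $R=S-S$, and write $jR$ for its $j$-fold sumset. By the Pl\"unnecke--Ruzsa inequality and Ruzsa's covering lemma, $2R\subseteq R+Q$ for some $Q\subseteq2R$ with $|Q|\le K_2^5$. So every element of $jR$ is an element of $R$ plus $\sum_{q\in Q}m_qq$, with $0\le m_q<j$. Expand each $m_q$ in base $p$, and note that $p^tq\in2R$ for all $t\ge0$. This shows that every element of $jR$ is a sum of at most $1+2pK_2^5(\log j+1)$ elements of $R$. For a large constant $j$ we obtain $jR=(j-1)R$. This set is then a subgroup, of size at most $K_2^{2j}|S|$.

The set $S$ lies in one coset of this subgroup, and $(p-1)s\in R$ for $s\in S$. So $S$ generates a group of order $\mu=O(|S|)$. If $D\le p^\gamma<pD$, then $\phi$ divides $t^{\mu p^\gamma}-1$. Thus $X$ lies in the fixed field of $\sigma^{\mu p^\gamma}$, which has dimension $O(D|S|)$ and is bounded by \eqref{e:S}.
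\end{proof}

The next lemma is our source of ring-like subspaces.

\begin{lemma}\label{l:low}
For all $D,\tau>0$ there is $\eta\in(0,\tau/8]$ with the following property. Let $E,Y,T$ be bounded subspaces, and $Z\subseteq Y$ a set, with $d(Y)\le D$ and $d(E),d(Z)\ge\tau$. Suppose that for every $z\in Z$, multiplication by $z$ has rank at most $\eta\ell$ as a map $E\to F/T$. Then $E$ has a ring-like subspace $E'$ with $d(E')\ge d(E)-\tau/4$.
\end{lemma}
\begin{proof}
Put $\delta=\tau/(4C_0(C_1+1))$ and $\eta=2^{-D/\delta-1}\delta$. Let $Z_0=Z$ and $Z_{j+1}=Z_j+Z_j\subseteq Y$. For some $j\le D/\delta$ we have $d(Z_{j+1})<d(Z_j)+\delta$. By Theorem \ref{t:pfr} there is a subspace $Y'$, with $|Y'|\le|Z_j|$, containing at least $(2N^\delta)^{-C_1}|Z_j|$ elements of $Z_j-Z_j$. In particular $d(Y')\ge\tau-C_1\delta$.

Each of these elements has rank at most $2^{j+1}\eta\ell\le\delta\ell$. So $yw\in T$ for a proportion at least $N^{-(C_1+1)\delta-o(1)}$ of the pairs in $Y'\times E$. Theorem \ref{t:rank} gives $Y''\subseteq Y'$ and $E'\subseteq E$, of codimension at most $(\tau/4+o(1))\ell$, with $Y''\cdot E'$ bounded. Both are positive, so $Y''\sim E'$.
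\end{proof}

\begin{lemma}\label{l:div}
Let $H$ be a subfield, and $V\subseteq F$ a vector space over $H$ with $\dim_HV=O(1)$. Then there is a subfield $H'\supseteq H$ with $[H':H]=O(1)$ and $d(\G\cap V)\le d(\G\cap H')$.
\end{lemma}
\begin{proof}
Pass to the ultraproducts of $H,V,F$, keeping the same letters. The field $L=H(V)$ is finitely generated over $H$, so the algebraic closure $H'$ of $H$ in $L$ is a finite extension. By \L o\'s's theorem, $H'$ is the ultraproduct of extensions of the original fields $H$, of constant degree.

Take a normal projective variety over $H'$ with function field $L$, and an effective Weil divisor $\mathcal D$ such that ${\rm div}(x)+\mathcal D\ge0$ for all nonzero $x\in V$. Fix $j$. If $x_1,\ldots,x_j\in V$ have a given product $y\ne0$, then
$$\sum_{t=1}^j({\rm div}(x_t)+\mathcal D)={\rm div}(y)+j\mathcal D .$$
The right-hand side has degree $j\deg\mathcal D$, so it is an ordered sum of $j$ effective divisors in at most $M=j^{j\deg\mathcal D}$ ways. Also ${\rm div}(x_t)$ determines $x_t$ up to a factor in $H'^*$. Hence, for every $y\neq 0$, the tuples with product $y$ lie in at most $M$ cosets of $(H'^*)^j$. If $L=H'$, this is trivially true with $M=1$.

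This is a first-order statement, so it holds in the original finite fields. Counting $j$-tuples from $\G\cap V$ according to their product gives $|\G\cap V|^j\le MN|\G\cap H'|^j$. Take limits, and then let $j\to\infty$.
\end{proof}

We now turn to the construction of the subfield.

\medskip\noindent{\bf Step 1: overlaps.}
Choose a bounded subspace $W$ with $d(\P(W))>\rho-\epsilon/4$. Call the nonempty sets $\G\cap(x+W)$ {\em pieces}. By dyadic pigeonholing there is $M\ge1$ such that the union $U$ of the pieces with sizes in $[M,2M)$ satisfies
\begin{equation}\label{e:U}
M|U|\ge N^{\rho-\epsilon/4}.\qquad\mbox{As }M\le|U|,\mbox{ also}\qquad d(U)\ge\rho/2-\epsilon/8 .
\end{equation}
Let $\Omega$ be the set of triples $\omega=(b,a,a')$ with $b\in\Z/n\Z$, $a\in U$ and $a'\in\sigma^bU$, equipped with the uniform measure. Define
$$E_\omega=(W/a)\cap\big((\sigma^bW)/a'\big),\qquad Z_\omega=\{v\in\G:\ v-1\in E_\omega\}.$$
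Since $\sigma\G=\G$, the set $\sigma^bU$ is a union of pieces for $\sigma^bW$. So for $v\in Z_\omega$ the triple $\omega v:=(b,av,a'v)$ belongs to $\Omega$, and
\begin{equation}\label{e:move}
E_{\omega v}=E_\omega/v,\qquad Z_{\omega v}=Z_\omega/v .
\end{equation}
Hence the sets $\{\omega v:v\in Z_\omega\}$ partition $\Omega$. In particular, if $\omega$ is uniform in $\Omega$ and $v$ is uniform in $Z_\omega$, then $\omega v$ is uniform in $\Omega$.

Put $\tau=\epsilon/3$. We claim that
\begin{equation}\label{e:Z}
|Z_\omega|>N^\tau\quad\mbox{for a proportion }1-o(1)\mbox{ of }\omega\in\Omega .
\end{equation}
Fix $b$, and let $\mathcal R$ be the set of pairs $(a,a')$ with $|Z_\omega|\le N^\tau$. At least $|\mathcal R|/N$ of them have a common ratio $\gamma=a/a'\in\G$. For each of these choose
$$x\in\G\cap(a+W),\qquad x'\in\G\cap(a+\gamma\sigma^bW).$$
There are at least $M^2$ choices, and $(x,x')\in\P(W+\gamma\sigma^bW)$. If $(x,x')$ arises from both $a$ and $\tilde a$, then $\tilde a-a\in W\cap\gamma\sigma^bW=aE_\omega$, that is, $\tilde a/a\in Z_\omega$. So each $(x,x')$ arises at most $N^\tau$ times. By the definition of $\rho$,
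$$|\mathcal R|\,M^2N^{-1-\tau}\le|\P(W+\gamma\sigma^bW)|\le N^{\rho+o(1)},$$
uniformly in $b$ and $\gamma$. With \eqref{e:rho} and \eqref{e:U} this gives
$$|\mathcal R|/|U|^2\le N^{1+\tau-\rho+\epsilon/2+o(1)}\le N^{-\epsilon/6+o(1)},$$
which proves \eqref{e:Z}.

\medskip\noindent{\bf Step 2: an invariant subspace containing the overlaps.}
For a subspace $T$ write $r_T(\omega)=\dim\big(E_\omega/(E_\omega\cap T)\big)$. We claim that for every $\kappa>0$ there is a bounded $\sigma$-invariant $T$ with
\begin{equation}\label{e:T}
\Ex_\omega\,r_T(\omega)\le\kappa\ell .
\end{equation}
Let $Y=(\sigma^bW)/a'$, with $(b,a')$ uniform. The law of this random subspace is $\sigma$-invariant. Choose a constant $\lambda>0$ with $\lambda\dim W\le\kappa\ell$. By Lemma \ref{l:min}, the function
$$\Phi(X)=\lambda\dim X-\Ex\dim(X\cap Y)$$
has a $\sigma$-invariant minimiser $T$. It is bounded, since $\Phi(T)\le0$ gives $\lambda\dim T\le\dim W$. For each $a\in U$, the inequality $\Phi(T)\le\Phi(T+W/a)$ gives
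$$\Ex\big[\dim\big((T+W/a)\cap Y\big)-\dim(T\cap Y)\big]\le\lambda\dim W .$$
The space $(T+W/a)\cap Y$ contains $(T\cap Y)+E_\omega$, so the bracket is at least $r_T(\omega)$. Averaging over $a$ proves \eqref{e:T}.

\medskip\noindent{\bf Step 3: the overlaps meet a subfield.}
Let $T_1$ satisfy \eqref{e:T} with $\kappa_1=\tau/60$. Let $\eta$ be given by Lemma \ref{l:low} for the parameters $d(T_1)+1$ and $\tau/2$. Then let $T_2$ satisfy \eqref{e:T} with $\kappa_2=\eta/30$. Call $\omega$ {\em good} if
$$|Z_\omega|>N^\tau,\qquad r_{T_2}(\omega)\le10\kappa_2\ell,\qquad\Ex_{v\in Z_\omega}r_{T_j}(\omega v)\le10\kappa_j\ell\quad(j=1,2).$$
By \eqref{e:Z}, the uniformity of $\omega v$ and Markov's inequality, at least half of the triples are good.

Fix any good $\omega=(b,a,a')$, and put $E=E_\omega$. As $Z_\omega-1\subseteq E$, we have $\dim E>\tau\ell$. By \eqref{e:move}, $r_T(\omega v)$ is the rank of multiplication by $1/v$ as a map $E\to F/T$. So for at least a third of the elements $v\in Z_\omega$, this rank is at most $\tau\ell/2$ for $T=T_1$ and at most $\eta\ell$ for $T=T_2$.

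For each such $v$, a proportion at least $\frac12N^{-\tau/2}$ of the nonzero $w\in E$ satisfy $w/v\in T_1$. Hence there is a single $w\ne0$ for which $w/v\in T_1$ holds for at least $\frac16N^{\tau/2}$ of these $v$. Their inverses form a set $Z\subseteq T_1/w$ with $d(Z)\ge\tau/2$.

Lemma \ref{l:low}, applied with $Y=T_1/w$ and $T=T_2$, gives a ring-like $E'\subseteq E$ with $d(E')\ge7\tau/8$. Since $r_{T_2}(\omega)\le\eta\ell/3$, the subspace $E'\cap T_2$ is positive, and therefore ring-like. It lies in $W/a$. By Lemma \ref{l:frob}, there is a bounded subfield $H$ such that $aH\cap W$ is positive.

\medskip\noindent{\bf Step 4: conclusion.}
Step 3 applies to every sequence of good triples, so its conclusion is uniform. That is, there is a constant $c>0$ such that every $a$ occurring in a good triple has a subfield $H$ with
$$\dim H\le\ell/c,\qquad\dim(aH\cap W)\ge c\ell .$$
At least half of the elements of $U$ occur in good triples, and there are at most $\ell/c$ subfields of dimension at most $\ell/c$. So one subfield $H$ serves for all $a$ in a set $U'\subseteq U$ with $d(U')=d(U)$.

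If $a_1,\ldots,a_m\in U'$ are linearly independent over $H$, then the subspaces $a_tH\cap W$ are independent, so $mc\ell\le\dim W$. Thus $U'$ spans a vector space of dimension $O(1)$ over $H$. Lemma \ref{l:div} and \eqref{e:U} provide a bounded subfield $H'$ with
$$2d(\G\cap H')\ge2d(U)\ge\rho-\epsilon/4 .$$
This contradicts \eqref{e:rho}, and proves Theorem \ref{t:sub}. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{AKZ} K. Adiprasito, D. Kazhdan, T. Ziegler, {\em On the Schmidt and analytic ranks for trilinear forms}, arXiv:2102.03659.

\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut, D. Zhelezov, {\em The sum-product conjecture is false for real numbers}, arXiv:2605.28781.

\bibitem{BC} J. Bourgain, M.-C. Chang, {\em A Gauss sum estimate in arbitrary finite fields}, C. R. Math. Acad. Sci. Paris 342 (2006).

\bibitem{CCS} A. Cochrane, T. Cochrane, C. Spencer, {\em Stepanov's method and uniform sumset estimates in arbitrary finite fields}, arXiv:2611.28533.

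\bibitem{CM} A. Cohen, G. Moshkovitz, {\em Structure vs. randomness for bilinear maps}, Discrete Analysis (2022).

\bibitem{CZ} A. Cohen, D. Zakharov, {\em Moderate-doubling sets in $\F_2^n$ intersect subspaces}, arXiv:2512.19884.

\bibitem{ES} P. Erd\H os, E. Szemer\'edi, {\em On sums and products of integers}, Studies in Pure Mathematics, Birkh\"auser, 1983, 213--218.

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners, T. Tao, {\em On a conjecture of Marton}, Ann. of Math. 201 (2025).

\bibitem{GGMT2} W. T. Gowers, B. Green, F. Manners, T. Tao, {\em Marton's conjecture in abelian groups with bounded torsion}, arXiv:2404.02244.

\bibitem{Ham} Y. O. Hamidoune, {\em An isoperimetric method in additive theory}, J. Algebra 179 (1996).

\bibitem{HBK} D. R. Heath-Brown, S. V. Konyagin, {\em New bounds for Gauss sums derived from $k$th powers, and for Heilbronn's exponential sum}, Q. J. Math. 51 (2000).

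\bibitem{KP} D. Kazhdan, A. Polishchuk, {\em Almost invariant subspaces and operators}, arXiv:2107.08085.

\bibitem{Lam} A. Lampert, {\em Slice rank and analytic rank for trilinear forms}, arXiv:2404.19704.

\bibitem{Lec} C. Lecouvey, {\em Pl\"unnecke and Kneser type theorems for dimension estimates}, Combinatorica 34 (2014).

\bibitem{Lew} M. Lewko, {\em A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023.

\bibitem{MX} C. Miao, R. Xie, {\em The Szemer\'edi--Trotter estimate in finite field with its applications}, arXiv:2609.35190.

\bibitem{Moh} A. Mohammadi, {\em Improved bounds on Gauss sums in arbitrary finite fields}, Int. J. Number Theory 15 (2019).

\bibitem{Mud} A. Mudgal, {\em An Elekes--R\'onyai theorem for sets with few products}, Int. Math. Res. Not. (2024).

\bibitem{MRSS} B. Murphy, M. Rudnev, I. D. Shkredov, Yu. N. Shteinikov, {\em On the few products, many sums problem}, J. Th\'eor. Nombres Bordeaux 31 (2019).

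\bibitem{Park} J. Park, {\em Dimension-free exponential entropy quotients over $\F_2$}, arXiv:2610.38525.

\bibitem{Pet} G. Petridis, {\em New proofs of Pl\"unnecke-type estimates for product sets in groups}, Combinatorica 32 (2012), 721--733.

\bibitem{RSS} M. Rudnev, G. Shakan, I. D. Shkredov, {\em Stronger sum--product inequalities for small sets}, Proc. Amer. Math. Soc. 148 (2020).

\bibitem{TV} T. Tao, V. Vu, {\em Additive Combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
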